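\documentclass[11pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\st{\mathrm{ST}}
\def\ex{\mathrm{ex}}
\def\B{\mathcal{B}}

\title{A note on the parallel complexity of sorting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\st_p(n)$ be the least number of steps in which $p$ deterministic processors can sort $n$ integers, when the processors have unlimited computational power and share an unbounded memory with concurrent reads and priority writes. A 1987 paper of Meyer auf der Heide and Wigderson shows that $\st_n(n)=\Omega(\sqrt{\log n})$, and the work of Beame and H\aa stad gives $\Omega(\log n/\log\log n)$. We close the remaining gap to the upper bound $O(\log n)$.

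\begin{itemize}
\item We prove that $\st_p(n)=\Omega(\log n/\log(2p/n))$ for all $p\geq n$. Hence $\st_n(n)=\Theta(\log n)$.

\item If the number of memory cells is bounded by any function of $n$, then $n$ processors need $\Theta(\log n)$ steps even to decide whether the integers are distinct.
\end{itemize}
\end{abstract}

\section{Introduction}

Two results from the 1980s limit the speed of parallel sorting. The first, due to Alon, Azar and Vishkin \cite{aav}, concerns Valiant's model \cite{valiant}, in which the input can be examined only by comparisons.\footnote{All logarithms are to base 2, and $[n]=\{1,\ldots,n\}$.}

\begin{theorem}
\label{comp}
For $n\leq p\leq n^2$, the number of rounds needed to sort $n$ elements with $p$ comparisons per round is $\Theta(\log n/\log(2p/n))$.
\end{theorem}

\noindent For $p=n$, the lower bound just says that sorting takes $\log n!$ comparisons. However, integers can also be hashed, used as addresses, or packed into one word, and in this way they can be sorted with $O(n\log\log n)$ operations \cite{ahnr}. The second result, due to Meyer auf der Heide and Wigderson \cite{mw}, places no restriction on the operations.

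\begin{theorem}
\label{mw}
A priority PRAM with $n$ processors needs $\Omega(\sqrt{\log n})$ steps to sort $n$ integers.
\end{theorem}

A \emph{priority PRAM} (parallel random access machine) consists of processors $1,\ldots,p$ and shared memory cells $0,1,2,\ldots$, each of which holds an integer of any size. At the start, cells $1,\ldots,n$ hold the positive integers $x_1,\ldots,x_n$ and the other cells hold 0. In one step, every processor reads a cell and changes its state, and then every processor writes to a cell.\footnote{A processor with nothing to write can use a cell set aside for this purpose.} The new state is an arbitrary function of the old state and the value read. The addresses and the value written are arbitrary functions of the current state. If several processors write to one cell, the one with the smallest index succeeds. The machine is deterministic, and it may depend on $n$ in any way.

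We write $\st_p(n)$ for the least $T$ such that some priority PRAM with $p$ processors, given any $n$ distinct positive integers, has them in increasing order in cells $1,\ldots,n$ after $T$ steps. The whole input can be collected in one cell along a binary tree, so $\st_n(n)=O(\log n)$. The algorithms of Ajtai, Koml\'os and Szemer\'edi \cite{aks} and of Cole \cite{cole} achieve this bound with comparisons alone.

Theorem \ref{mw} left open whether $n$ processors can sort in $o(\log n)$ steps. Beame and H\aa stad \cite{bh} showed that
$$\st_n(n)=\Omega(\log n/\log\log n),$$
and to our knowledge this has remained the best lower bound. It holds for any polynomial number of processors and for integers of polynomial size, and for such integers it is attained with $n$ processors \cite{bhatt}. Breslauer et al.~\cite{bcdm} gave general methods for transferring comparison lower bounds to the PRAM, but these do not recover Theorem \ref{comp}. The difficulty is that after $t$ steps a processor may know about $2^t$ of the integers, so a single read can perform a great many comparisons. We show that the lower bound of Theorem \ref{comp} nevertheless holds for the PRAM.

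\begin{theorem}
\label{main}
For $p\geq n\geq 2$, we have
$$\st_p(n)\geq \frac{\log n}{168\log(16\lceil p/n\rceil)}.$$
In particular, $\st_n(n)=\Theta(\log n)$.
\end{theorem}

The proof also applies to \emph{element distinctness}, the problem of deciding whether $x_1,\ldots,x_n$ are pairwise distinct. With infinitely many cells, $n$ processors solve it in constant time by using the $x_i$ as addresses. With finitely many cells, the arguments of Ragde, Steiger, Szemer\'edi and Wigderson \cite{rssw} and of Boppana \cite{boppana} give the lower bounds $\Omega(\sqrt{\log n})$ and $\Omega(\log n/\log\log n)$, respectively (see also \cite{edmonds}).

\begin{corollary}
\label{ed}
On priority PRAMs with $n$ processors and finitely many cells, the number of steps needed for element distinctness is $\Theta(\log n)$. The lower bound holds however fast the number of cells grows with $n$.
\end{corollary}

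\section{Proof of Theorem \ref{main}}

Fix a machine with $p\geq n$ processors that runs for $T$ steps, and set
$$A=16\lceil p/n\rceil\qquad\mbox{and}\qquad M_j=A^{16^j}\quad(j\geq 0).$$

We first restrict the input so that the communication depends only on the order of $x_1,\ldots,x_n$. This reduction is due to Meyer auf der Heide and Wigderson \cite{mw}. We then describe an adversary that reveals $O(n\log A)$ bits about this order per step. Measuring an adversary's losses by information follows Boppana \cite{boppana}, and our treatment of cells with many possible writers adapts an idea used by Chaudhuri \cite{chaudhuri}. The new ingredient is that the adversary controls all future steps at once. It ensures that, $j$ steps ahead, each processor has at most $M_j$ possible views of the computation, however many integers it already knows. This is few enough for a union bound.

\medskip

We begin with the reduction. At any time, the \emph{record} of a cell tells where its content came from. Initially it is the symbol $m$ for cell $m\in[n]$, and a blank symbol for the other cells. After a write, it is the history of the successful writer at that time. The \emph{history} of a processor at time 0 is its index. Its history at time $s\geq 1$ is the pair consisting of its history at time $s-1$ and the record of the cell that it reads in step $s$.

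For a record or history $h$, let $K(h)\subset[n]$ be the set of input symbols that occur in $h$. We say that $h$ \emph{knows} these indices. A history at time $s$ knows at most $2^s$ indices. By induction, the content of a cell with record $h$, or the state of a processor with history $h$, is a function of $h$ and $(x_m)_{m\in K(h)}$.

A \emph{view} is a history $h$ together with a linear order on $K(h)$. On an input with distinct entries, the view of a processor is its history with the order given by the values $x_m$. There are finitely many views up to time $T$. For a fixed view, the address written in the current step and the address read in the next step are functions of the set $\{x_m:m\in K(h)\}$. Let $\mathcal F$ consist of all these functions and the constant functions $1,\ldots,n$.

For a $k$-element set $Y$ of integers and $J\subset[k]$, let $Y_J$ be the set of elements of $Y$ whose ranks in $Y$ belong to $J$.

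\begin{lemma}
\label{ramsey}
There is an infinite set $I$ of positive integers such that, on subsets of $I$, every $f\in\mathcal F$ has the form $f(Y)=f^*(Y_{J(f)})$ with $f^*$ injective. Moreover, any two of the functions $f^*$ are identical or have disjoint ranges.
\end{lemma}

\begin{proof}
The canonical Ramsey theorem of Erd\H os and Rado \cite{er} states that for every function $f$ on the $k$-subsets of an infinite set of positive integers, there are an infinite subset and a set $J\subset[k]$ such that, on this subset, $f(Y)=f(Z)$ if and only if $Y_J=Z_J$. Applying it to each $f$ in turn gives the first assertion.

By Ramsey's theorem we may also assume that, for all $f,g\in\mathcal F$, whether $f^*(U)=g^*(V)$ depends only on the order relations among the elements of $U$ and $V$. Suppose that equality holds for some $U\neq V$, say with $U\not\subset V$. The same order relations can be realized by two pairs $(U_1,V_1)$ and $(U_2,V_1)$ with $U_1\neq U_2$, which contradicts the injectivity of $f^*$. So equality can hold only for $U=V$, and then it holds for all such pairs.
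\end{proof}

From now on the inputs have distinct entries from $I$. Every address chosen by a view then has the form $f^*(\{x_m:m\in X\})$, where the pair $(f^*,X)$ depends only on the view. By Lemma \ref{ramsey}, two such addresses are equal on a given input exactly when the pairs are equal. We may therefore regard the pairs themselves as the cells. With this convention, \emph{the view of a processor determines the cell that it writes and the cell that it reads next}. By induction on time, all views and records depend only on the linear order $\pi$ that the input induces on $[n]$. We call them the \emph{run} on $\pi$.

\medskip

The adversary maintains an ordered partition $\B=(B_1,B_2,\ldots)$ of $[n]$ into \emph{blocks}. An order is \emph{consistent} with $\B$ if it satisfies $B_1<B_2<\cdots$. There are $\|\B\|=\prod_i|B_i|!$ such orders. A \emph{refinement} $\B'$ is obtained by splitting each block into consecutive blocks, and its \emph{cost} is $\log(\|\B\|/\|\B'\|)$. Costs add under successive refinements. A labeling of $[n]$ by integers defines a refinement, in which each block is split according to the labels, in increasing order.

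\begin{lemma}
\label{cost}
The following hold for every ordered partition.
\begin{enumerate}[label={(\arabic*)}]
\item A labeling with values in $[L]$ costs at most $n\log L$.
\item A labeling with $m\geq1$ values in $[L]$ and all other values 0 costs at most $m\log(enL/m)$.
\item For every graph on $[n]$ with at most $E$ edges, there is a refinement of cost at most $n\log(e(1+E/n))$ in which no block contains an edge.
\end{enumerate}
\end{lemma}

\begin{proof}
The cost of a labeling is the logarithm of the number of labelings obtained from it by permuting the indices inside the blocks. This number is at most $L^n$ in (1), and at most ${n\choose m}L^m$ in (2). For (3), color the graph greedily with the colors $0,1,2,\ldots$. The color of a vertex is at most the number of its earlier neighbors, so the colors sum to at most $E$. There are ${n+E\choose n}$ labelings by nonnegative integers with this property.
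\end{proof}

The \emph{pieces} of a set $K\subset[n]$ are its nonempty intersections with the blocks. The \emph{excess} of $K$ is
$$\ex(K)=\sum_{\mbox{\scriptsize pieces } Q}(|Q|-1),$$
and the \emph{core} of $K$ is the union of its pieces of size at least two. The core has at most $2\ex(K)$ elements, and its relative order determines the relative order of $K$ in any consistent order. Also, at most $\ex(K)^2$ pairs from $K$ lie in a common block.

A view is \emph{possible} if it occurs in the run on some consistent order. The excess of a view is the excess of the set that it knows. For $0\leq t\leq T$, we say that $\B$ is \emph{$t$-good} if
\begin{enumerate}[label={(\alph*)}]
\item every possible view at a time $s\leq t$ has excess 0, and
\item for $1\leq j\leq T-t$, every possible view at time $t+j$ has excess at most $16^j$.
\end{enumerate}
The partition with one block is 0-good. Notice that the views before time $s$ determine the histories at time $s$. Hence, if $\B$ is $t$-good, all consistent orders give the same views up to time $t$, and the same histories at time $t+1$.

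We say that time $s$ is \emph{$M$-bounded} if every processor has at most $M$ possible views at time $s$, and has a set of at most $M$ indices whose relative order determines this view among the consistent orders. We call such a set a \emph{support}.

A processor is a \emph{candidate} for a cell at time $s$ if it writes to this cell in step $s$ for some consistent order. The candidate of smallest index is the \emph{leader} of the cell. The cell is \emph{$W$-crowded} at time $s$ if it has more than $W$ candidates and, for some consistent order, its leader does not write to it in step $s$.

Refining the partition cannot increase an excess, or create a possible view or a candidate. So a refinement of a $t$-good partition is $t$-good, an $M$-bounded time stays $M$-bounded with the same supports, and a cell that is not $W$-crowded does not become $W$-crowded.

\begin{lemma}
\label{crowded}
Let $M\geq 64$ and suppose that time $s$ is $M$-bounded. Then there is a refinement of cost at most $p/M$ in which no cell is $M^4$-crowded at time $s$.
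\end{lemma}

\begin{proof}
Set $W=M^4$, and fix a support $D_i$ of size at most $M$ for each processor $i$. A processor is a candidate for at most $M$ cells, so there are at most $R=pM/W$ crowded cells. Let $\Phi$ be the sum of $\ex(D_i)$ over all pairs $(c,i)$ such that $i$ is a candidate for the cell $c$. Then $0\leq\Phi\leq pM^2$, and no term of this sum increases under refinement.

We refine in rounds until no crowded cell is left. Consider a round that starts with $r\geq1$ crowded cells. For each crowded cell $c$, let $C_c$ be the core of the support of its leader. This core is nonempty, since otherwise the leader would have only one possible view and would always write to $c$. Select a maximal family of crowded cells whose sets $C_c$ are pairwise disjoint, and let $f\geq1$ be its size.

For each selected cell $c$, choose a consistent order in which its leader writes to $c$. Give the $q$-th smallest element of $C_c$ in this order the label $2q-1$ or $2q$, using an independent fair coin for each element. Give all remaining indices the label 0, and refine by these labels. For every outcome of the coins, each selected set $C_c$ now has the chosen relative order in all consistent orders. Thus the leader of $c$ always writes to $c$, and the $f$ selected cells are no longer crowded.

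Now let $c$ be any of the $r$ cells, and let $i$ be its leader at the start of the round. By maximality, $C_c$ contains an index $u$ with a nonzero label. By the definition of the core, some other index $v\in D_i$ was in the same block as $u$. With probability at least $1/2$, the labels of $u$ and $v$ differ, and then the term $(c,i)$ of $\Phi$ decreases by at least one. We can therefore fix the coins so that $\Phi$ decreases by at least $r/2$.

Let $m\leq Mf$ be the number of nonzero labels, and set $Z=2eMpW$. By Lemma \ref{cost}(2) and the inequalities $n\leq p$ and $\log x\leq x$, the round costs at most
$$m\log\frac{2eMp}{m}=m\log\frac{Z}{r}+m\log\frac{r}{Wm}\leq Mf\log\frac{Z}{r}+\frac{r}{W}.$$

It remains to sum over the rounds. The decrease of $\Phi$ shows that $\sum r\leq 2pM^2$. Since a round lowers the number of crowded cells from $r$ to at most $r-f$, we also have
$$\sum f\log\frac{Z}{r}\leq\sum_{1\leq q\leq R}\log\frac{Z}{q}\leq\int_0^R\log\frac{Z}{x}\,dx=R\log\frac{eZ}{R}\leq R\log(15W^2).$$
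So the total cost is at most
$$MR\log(15W^2)+\frac{2pM^2}{W}=\frac{p\log(60M^8)}{M^2}\leq\frac{p}{M}.$$
\end{proof}

\begin{lemma}
\label{future}
Every $t$-good partition has a refinement of cost at most $n$ in which time $t+j$ is $M_j$-bounded for all $0\leq j\leq T-t$.
\end{lemma}

\begin{proof}
Time $t$ is $M_0$-bounded, with empty supports. For $j=1,2,\ldots,T-t$ in turn, we show that time $t+j$ is $M_j$-bounded, and then we apply Lemma \ref{crowded} so that no cell is $M_j^4$-crowded at that time. The total cost is at most $\sum_{j\geq1}p/M_j\leq n$.

Suppose that this has been done for all smaller values of $j$, and write $M=M_{j-1}$. Fix a cell $c$. For $1\leq \ell<j$, either $c$ has at most $M_\ell^4$ candidates at time $t+\ell$, or its leader always writes to it and succeeds. In both cases there is a fixed set of at most $M_\ell^4$ processors that contains the successful writer, if there is one, and whose views at time $t+\ell$ determine the outcome of this step at $c$. Each of them has at most $M_\ell$ possible views and a support of size at most $M_\ell$. The record of $c$ after step $t$ is fixed, and so is the order of the set it knows. Hence the record of $c$ after step $t+j-1$, together with the order of the set it knows, has at most
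$$1+\sum_{\ell=1}^{j-1}M_\ell^5\leq 2M^5$$
possibilities, and it is determined by the relative order of a fixed set of at most $2M^5$ indices.

Now fix a processor. It has at most $M$ possible views at time $t+j-1$, and each of them determines the cell read in step $t+j$. So there are at most $2M^6$ possible pairs consisting of this view and the ordered record that is read. The pair is determined by the relative order of at most $M+2M^6\leq 3M^6$ indices.

Consider a pair that occurs for some consistent order. It specifies the new history and two ordered sets $K_1,K_2$, whose union $K$ is the set known at time $t+j$. By (b), we have $\ex(K)\leq16^j$. The order of a piece of $K$ of size $k\geq2$ is determined by the positions occupied by the elements of $K_1$, so it has at most $2^k\leq 4^{k-1}$ possibilities. Thus the pair gives rise to at most $4^{16^j}$ views. Which of them occurs is determined by the order of the core of $K$, a set of at most $2\cdot16^j$ indices.

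Altogether, the processor has at most $2\cdot4^{16^j}M^6$ possible views at time $t+j$, and a support of size at most $(3+4\cdot16^j)M^6$. Since $A\geq16$, both numbers are at most
$$2\cdot 4^{16^j}\cdot M^6\leq M_j^{1/8}\cdot M_j^{1/2}\cdot M_j^{3/8}=M_j.$$
\end{proof}

We can now move the adversary forward by one step.

\begin{lemma}
\label{step}
For $t<T$, every $t$-good partition has a $(t+1)$-good refinement of cost at most $84n\log A$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{future} and call the resulting partition $\B$. Below, pieces and possible views refer to $\B$. Set $L=A^{80}$, and refine $\B$ by independent uniformly random labels from $[L]$. For $j\geq2$, call a possible view at time $t+j$ \emph{bad} if its excess after this refinement is greater than $16^{j-1}$. We claim that each such view is bad with probability at most $M_j^{-2}$.

Let $K$ be the set known to the view, and set $q=16^{j-1}/2$. Call a piece of $K$ \emph{large} if it has at least eight elements, and \emph{small} otherwise. Going back two steps in a run in which the view occurs, we can write $K$ as a union of four sets, each of which has at most one element or is known to a possible view at a time $s\leq t+j-2$. Each of the four sets has excess at most $16^{j-2}$ in $\B$. A large piece of size $k$ contributes at least $k-4\geq k/2$ to the sum of these four excesses. Hence the large pieces have at most $8\cdot16^{j-2}=q$ elements in total, and they contribute at most $q$ to the new excess.

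List the elements of each small piece in a fixed order, and call an element a \emph{repeat} if it has the same label as an earlier element of its piece. The contribution of the small pieces to the new excess is the number of repeats. By (b), at most $16^j=32q$ elements are not first in their piece. Given all earlier labels, each of them is a repeat with probability at most $6/L$. A bad view has at least $q$ repeats, and this happens with probability at most
$$2^{32q}\left(\frac{6}{L}\right)^q\leq A^{-64q}=M_j^{-2},$$
as claimed.

Form a graph on $[n]$ by joining two indices if they lie in the same block of $\B$ and are both known to one bad view, or to one possible view at time $t+1$. Each processor has only one possible history at time $t+1$, and the set it knows has excess at most 16. So time $t+1$ contributes at most $256p$ edges. There are at most $pM_j$ possible views at time $t+j$, so the expected number of edges from bad views is at most
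$$\sum_{j\geq2}pM_j\cdot M_j^{-2}\cdot 256^j\leq p.$$
Fix the labels so that the graph has at most $257p$ edges, and refine once more by Lemma \ref{cost}(3). Now the possible views at time $t+1$ and all bad views have excess 0. Every other possible view at time $t+j$, $j\geq 2$, has excess at most $16^{j-1}$. Thus the partition is $(t+1)$-good. The three refinements together cost at most
$$n+80n\log A+n\log\big(e(1+257p/n)\big)\leq 84n\log A.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $T<\log n/(168\log A)$. Starting from the partition with one block and applying Lemma \ref{step} $T$ times, we obtain a $T$-good partition at a total cost of at most
$$84nT\log A<\frac n2\log n\leq\log n!.$$
Hence some block contains two indices $a$ and $b$. Choose a consistent order $\pi$ in which $a$ immediately precedes $b$, and let $\pi'$ be obtained by exchanging them. Then $\pi'$ is also consistent, so the runs on $\pi$ and $\pi'$ are the same. By (a), no history or record in this run knows both $a$ and $b$.

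Assume that the machine sorts. Let $r$ be the rank of $a$ in $\pi$, and let $h$ be the final record of cell $r$. The content of this cell is a function of $(x_m)_{m\in K(h)}$. It equals $x_a$ on every input from $I$ with order $\pi$. There are two such inputs that differ only in $x_a$, so $a\in K(h)$. The same argument with $\pi'$ gives $b\in K(h)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ed}]
The upper bound follows by collecting the input in one cell. For the lower bound, let $p=n$ and $T<\log n/672$, and suppose that the answer is left in cell 1. The first paragraph of the preceding proof applies to any machine, so we can take $\pi$, $a$ and $b$ as there. Since there are finitely many cells, the injectivity of $f^*$ forces $J(f)=\emptyset$ for all $f\in\mathcal F$. That is, the actual addresses depend only on the views.

Take an input $x$ from $I$ that is ordered according to $\pi$, except that $x_a=x_b$. Space its entries so that an input from $I$ with order $\pi$ can be obtained by lowering $x_a$, and also by raising $x_b$. By induction on time, $x$ produces the same histories and records as $\pi$. Indeed, each of these histories knows at most one of $a$ and $b$, so the entries of $x$ that it knows are distinct and ordered according to $\pi$, and it uses the same addresses as in the run on $\pi$. The final record of cell 1 misses $a$ or $b$. Changing the corresponding entry makes the entries distinct without changing the answer, so the machine errs on one of the two inputs.
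\end{proof}

\section{Concluding remarks}

Theorem \ref{main} does not depend on the form of the output. Suppose that the machine only has to leave in cell $m$ the rank of $x_m$, or the index of the next larger entry. Then some output cell must have different contents for $\pi$ and $\pi'$. Its record misses $a$ or $b$, so there are inputs with these two orders that agree on every index it knows, and we again have a contradiction.

The table below collects the bounds for deterministic priority PRAMs with $n$ processors.

\begin{center}
\renewcommand*\arraystretch{1.4}
\begin{tabular}{|l|c|c|}
\hline
problem & number of steps & references\\ \hline
sorting integers of polynomial size & $\Theta(\log n/\log\log n)$ & \cite{bh,bhatt}\\
sorting arbitrary integers & $\Theta(\log n)$ & Theorem \ref{main}\\
element distinctness, infinite memory & $\Theta(1)$ & see \cite{rssw}\\
element distinctness, finite memory & $\Theta(\log n)$ & Corollary \ref{ed}\\ \hline
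\end{tabular}
\end{center}

The first row shows that Theorem \ref{main} needs large integers. The finite form of Lemma \ref{ramsey} would give an enormous bound on their size, and we do not know how large they really have to be. We have also not determined $\st_p(n)$ when $p/n$ tends to infinity slowly. For $2n\leq p\leq n\log n$, Theorem \ref{main} gives $\Omega(\log n/\log(2p/n))$, while Cole's algorithm \cite{cole} takes $O(\log n/\log\log(2p/n))$ steps.

\end{document}
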